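\documentclass[letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\sgn}{sgn}

\title[Failure of the energy balance]{Anomalous Dissipation and Failure of the Energy Balance for Incompressible Flows with Fixed Data in two Space Dimensions}
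\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the two-dimensional Navier-Stokes equations on the torus can dissipate energy anomalously when neither the initial velocity nor the force depends on the viscosity. The initial velocity has finite energy, and the force belongs to $L^q_tL^2_x$ for every finite $q$ and is arbitrarily small. Along a sequence of viscosities tending to zero, a fraction of the energy as close to one as we wish is dissipated. The limit is a weak solution of the Euler equations that is continuous in $L^2$ and violates the energy balance. The initial velocities we construct are dense in $L^2$, and each of them dissipates anomalously for a residual set of forces in $L^2_tL^2_x$.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns the incompressible Navier-Stokes equations on the torus $D=\R^2/\Z^2$,
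\begin{equation}\label{NS}
\begin{split}
\partial_t u_\nu+u_\nu\cdot\nabla u_\nu+\nabla p_\nu&=\nu\Delta u_\nu+f,\\
\Div u_\nu&=0,\\
u_\nu(0,x)&=\bar u(x),
\end{split}
\end{equation}
in the limit $\nu\to0$. The initial velocity $\bar u\in L^2(D)$ and the force $f\in L^2((0,T)\times D)$ are divergence free and independent of $\nu$. The solutions are unique and satisfy
\begin{equation}\label{NSbalance}
\norm{u_\nu(t)}_{L^2}^2+2\nu\int_0^t\norm{\nabla u_\nu}_{L^2}^2ds=\norm{\bar u}_{L^2}^2+2\int_0^t(f,u_\nu)\,ds .
\end{equation}
One speaks of \emph{anomalous dissipation} if the viscous term in \eqref{NSbalance} stays away from zero along a sequence $\nu\to0$. For $\nu=0$ we obtain the Euler equations, whose smooth solutions obey the energy balance
\begin{equation}\label{balance}
\norm{u(t)}_{L^2}^2=\norm{\bar u}_{L^2}^2+2\int_0^t(f,u)\,ds .
\end{equation}
As Onsager predicted~\cite{On}, conservation of energy extends to weak solutions with H\"older exponent above $1/3$~\cite{CET} and can fail below that exponent, both in three dimensions~\cite{Is} and in two~\cite{GR}. These counterexamples come from convex integration~\cite{DS09}, which does not say whether they are limits of solutions of \eqref{NS}.

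For such limits, the dimension is expected to matter. Anomalous dissipation is a basic hypothesis of three-dimensional turbulence, and forced examples are known~\cite{BD,Ch}. In the theory of two-dimensional turbulence~\cite{Kr}, energy moves to large scales and its viscous dissipation vanishes with $\nu$. The rigorous results support this picture. Vanishing viscosity limits conserve energy if the initial vorticity is in $L^p$ with $p>1$~\cite{CLLS}. There is no anomalous dissipation if it is a measure whose singular part has one sign~\cite{DP24,ELL}. For general data of finite energy, the results are conditional. Lanthaler, Mishra and Par\'es-Pulido~\cite{LMP} proved that \eqref{balance} is equivalent to strong convergence in $L^2((0,T)\times D)$ when $f=0$. Jin, Lanthaler, Lopes Filho and Nussenzveig Lopes~\cite{JLLN} included square integrable forces, and Rohner and Weber~\cite{RW} included additive noise, with tightness of the laws in place of strong convergence. De Rosa and Park~\cite{DP25} showed that only compactness at the scale $\sqrt\nu$ matters for the dissipation. These works leave open whether the compactness always holds, and hence whether a two-dimensional flow with fixed square integrable data and force can dissipate anomalously at all.

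We prove that it can. In Theorem~\ref{main} we construct one initial velocity $\bar u$ and one arbitrarily small force $f\in\bigcap_{q<\infty}L^q_tL^2_x$ for which viscosity removes nearly all of the energy along a sequence $\nu_n\to0$. The solutions converge to a weak solution $u\in C([0,T];L^2)$ of the Euler equations for which \eqref{balance} fails at every positive time. Every smooth Euler flow can be approximated in $C([0,T];L^2)$ by such solutions. Moreover, the same $\bar u$ dissipates anomalously for all forces in a dense $G_\delta$ subset of $L^2_tL^2_x$. A force in this class cannot produce an anomaly from smooth data (Remark~\ref{rem:smooth}), so the roughness of $\bar u$ is essential.

The construction rests on one elementary flow. A thin, fast jet running around a closed material curve keeps its circulation. Its energy is therefore proportional to the inverse square of the length of the curve, and it pushes on the surrounding fluid like a surface tension of the wrong sign. We use such jets in three ways. Jets on varying curves, switched on one after another, exert any prescribed Reynolds stress and collect the energy that the large scales lose. A thin rotating ring, which winds and unwinds the jets, passes this energy from each jet to the next, so that the switching needs only a small force. Finally, one jet with a profile oscillating at the scale $\sqrt\nu$ is shortened by the others. It starts with arbitrarily little energy, is amplified, and is consumed by viscosity. An iteration then makes the data independent of $\nu$.

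Several ideas are borrowed. The amplification is a form of the classical Kelvin-Orr mechanism, and the loss of compactness is a concentration in the sense of DiPerna and Majda~\cite{DM}. Shnirelman~\cite{Sh} showed that parallel flows of equal energy and momentum can be connected by forces that are small in $L^1_tL^2_x$, and used that thin layers can be modified at little cost. The iteration follows the scheme by which De Lellis and Sz\'ekelyhidi~\cite{DS10} obtain wild initial data from subsolutions. Activating one building block at a time, and correcting by a time integral, is the chattering principle of control theory. It appears in convex integration in~\cite{CL,BCK}.

We do not obtain the anomaly with $f=0$, or along every sequence $\nu\to0$. The example belongs to the setting of~\cite{RW} with vanishing noise coefficients, and we do not know whether it survives a nondegenerate noise.

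Section~\ref{sec:not} fixes the notation and describes the forces that closed curves can exert. In Section~\ref{sec:main} we state the theorem, construct the jets and the rotating ring, and carry out the iteration. The appendix contains a standard stability lemma.

\section{Notation and preliminary results}\label{sec:not}

Let $H$ be the space of divergence free fields in $L^2(D;\R^2)$ with zero mean, and let $P$ be the orthogonal projection onto $H$. We write $(\cdot,\cdot)$ and $\norm{\cdot}$ for the inner product and norm of $L^2(D)$, $\norm{\cdot}_{L^1}$ for the norm of $L^1(D)$, and $\norm{\cdot}_{L^q_t}$ for the norm of $L^q(0,T;H)$ or $L^q(0,T)$. Always $2\le q<\infty$. A \emph{smooth field} is an element of $C^\infty([0,T]\times D;\R^2)$ with values in $H$. Every $\phi\in H$ is of the form $\nabla^\perp\psi=(-\partial_2\psi,\partial_1\psi)$ with $\psi\in H^1(D)$ of zero mean. We fix a smooth even cutoff $\chi:\R\to[0,1]$ that equals $1$ on $[-1,1]$ and is supported in $(-2,2)$.

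We set
\[
\cN(v)=\partial_tv+P\Div(v\otimes v),\qquad
\cL(v,f)(t)=\norm{v(0)}^2-\norm{v(t)}^2+2\int_0^t(f,v)\,ds .
\]
A weak solution of the Euler equations is a field with $\cN(u)=f$ in distributions, and \eqref{balance} reads $\cL(u,f)=0$. For $\bar u\in H$ and $f\in L^2(0,T;H)$ we denote by $u_\nu[\bar u,f]$ the solution of \eqref{NS}. It is unique in $C([0,T];H)\cap L^2(0,T;H^1)$, depends continuously on $(\bar u,f)$ in this space, and satisfies \eqref{NSbalance}; see~\cite[Chapter III]{Te}.

The size of the Reynolds stress needed to produce a force $F\in H$ is measured by
\[
\norm{F}_*=\sup\{(F,\phi):\phi\in H\cap C^\infty,\ |e(\phi)|\le1\text{ on }D\}.
\]
Here $e(\phi)$ is the symmetric part of $\nabla\phi$ and $|\cdot|$ is the operator norm. Since $\Delta\phi=2\Div e(\phi)$ and the Green function has an integrable gradient, these test fields are uniformly bounded. This gives the first of the following estimates, and integration by parts gives the others:
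\begin{equation}\label{star}
\begin{gathered}
\norm{F}_*\le C\norm{F}_{L^1},\qquad \norm{\Delta v}_*\le C\norm{\nabla v},\\
\norm{P\Div\big((v+w)\otimes(v+w)-v\otimes v\big)}_*\le\norm{w}^2+2\int_D|v||w|\,dx .
\end{gathered}
\end{equation}

A \emph{curve} is a smooth immersed closed curve in $D$, and a \emph{disc} is a smoothly embedded closed disc. A curve $\Gamma$ has length $|\Gamma|$, unit tangent $\bt$, normal $\bn=\bt^\perp$ and curvature $\kappa$, with $\partial_s\bt=\kappa\bn$.

\begin{lemma}\label{lem:V}
For every curve $\Gamma$ there is $V(\Gamma)\in H$ such that, for all smooth $\phi\in H$,
\begin{equation}\label{defV}
(V(\Gamma),\phi)=\int_\Gamma\bt\cdot e(\phi)\bt\,ds=-\int_\Gamma\kappa\,\bn\cdot\phi\,ds .
\end{equation}
The map $\Gamma\mapsto V(\Gamma)$ is continuous from the $C^\infty$ topology to $H$.
\end{lemma}

\begin{proof}
If $\phi=\nabla^\perp\psi$, then $\bn\cdot\phi=\partial_s\psi$, so the right hand side equals $\int_\Gamma\psi\,\partial_s\kappa\,ds$. By the trace theorem, the measure $\partial_s\kappa\,ds$ is bounded in $H^{-3/4}(D)$, locally uniformly in $\Gamma$. It depends continuously on $\Gamma$ as a distribution, hence also in $H^{-1}(D)$.
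\end{proof}

We put $K(\Gamma)=V(\Gamma)/|\Gamma|$. If $\Gamma(t)$ is transported by a smooth field $v$, then
\begin{equation}\label{length}
\frac{d}{dt}\log|\Gamma|=(K(\Gamma),v).
\end{equation}
For an open set $O\subset D$, let $\mathcal C(O)$ be the closed convex hull in $H$ of all $K(\gamma)$, where $\gamma$ bounds an elliptical disc contained in $O$.

\begin{lemma}\label{lem:hull}
\emph{(a)} If $\Gamma\subset O$ is a curve, then $-K(\Gamma)\in\mathcal C(O)$.

\emph{(b)} If $D\setminus O$ is finite, then $\mathcal C(O)$ contains every $F\in H$ with $\norm{F}_*\le1$.
\end{lemma}

\begin{proof}
Let $\phi\in H$ and suppose that $(\cdot,\phi)\le c$ on $\mathcal C(O)$. By the Hahn-Banach theorem, it suffices to prove the same bound for $-K(\Gamma)$ and for $F$. Let $\phi_\delta$ be a mollification at scale $\delta$. Averaging over translates gives $(K(\gamma),\phi_\delta)\le c$ whenever $\gamma$ bounds an elliptical disc at distance greater than $\delta$ from $D\setminus O$. Shrink $\gamma$ to a segment with direction $\bt$, and then to a point. This gives $\bt\cdot e(\phi_\delta)\bt\le c$ for all unit vectors $\bt$. As $e(\phi_\delta)$ is trace free, $|e(\phi_\delta)|\le c$ at distance greater than $\delta$ from $D\setminus O$. Therefore $(-K(\Gamma),\phi)=\lim_{\delta\to0}(-K(\Gamma),\phi_\delta)\le c$, which proves (a).

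In case (b), $e(\phi)$ agrees on $O$ with a function bounded by $c$. The difference lies in $H^{-1}(D)$ and has finite support, so it vanishes. Thus $|e(\phi_\delta)|\le c$ on all of $D$, and $(F,\phi)\le c$.
\end{proof}

\section{Failure of the energy balance}\label{sec:main}

\subsection{Anomalous dissipation with fixed data}

By scaling, it is enough to state the result for $T=1$.

\begin{theorem}\label{main}
Let $v_0$ be a smooth solution of the Euler equations on $[0,1]$ with smooth force $f_0$. Let $E,\eps_0>0$, $0<\beta<1/2$ and $2\le q_0<\infty$. There exist
\[
\bar u\in H,\qquad f\in\bigcap_{q<\infty}L^q(0,1;H),
\]
a sequence $\nu_n\to0$, and a weak solution $u\in C([0,1];H)$ of the Euler equations with initial velocity $\bar u$ and force $f$, such that the following hold.
\begin{enumerate}
\item[(i)] $\norm{f-f_0}_{L^{q_0}_t}\le\eps_0$ and $\sup_t\norm{u(t)-v_0(t)}\le\sqrt E+\eps_0$.
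\item[(ii)] For every $t\in[0,1]$, the solutions $u_{\nu_n}=u_{\nu_n}[\bar u,f]$ satisfy $u_{\nu_n}(t)\to u(t)$ weakly in $L^2(D)$ and strongly in $L^p(D)$, $1\le p<2$, and
\[
\lim_{n\to\infty}2\nu_n\int_0^t\norm{\nabla u_{\nu_n}}^2ds=\frac{1-\beta}{1+\beta}\,Et^\beta .
\]
\item[(iii)] For every $t\in[0,1]$,
\[
\norm{u(t)}^2=\norm{\bar u}^2+2\int_0^t(f,u)\,ds-Et^\beta .
\]
\item[(iv)] For all $F$ in a dense $G_\delta$ subset of $L^2(0,1;H)$,
\[
\limsup_{\nu\to0}\ \nu\int_0^1\norm{\nabla u_\nu[\bar u,F]}^2dt>0 .
\]
\end{enumerate}
\end{theorem}

With $v_0=f_0=0$ and $\beta,\eps_0$ small, the dissipated fraction of $\norm{\bar u}^2$ is as close to one as we wish. With $f_0=0$, $v_0(0)$ an arbitrary smooth element of $H$, and $E,\eps_0$ small, we see that the velocities $\bar u$ are dense in $H$.

The proof needs two lemmas, which we combine in Proposition~\ref{prop}.

\subsection{Thin jets}

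\begin{definition}
A \emph{jet system} consists of a smooth field $v$ and finitely many triples $(\Gamma_i,a_i,\mu_i)$. Here $\Gamma_i(t)$ is an embedded curve transported by $v$, $a_i(t)$ is a smooth function and $\mu_i\ge0$ is a constant. We require $\Gamma_i\cap\Gamma_j=\emptyset$ whenever $i\ne j$ and the supports of $a_i$ and $a_j$ meet. We set
\[
g_i=\dot a_i+\Big(\frac{d}{dt}\log|\Gamma_i|+\mu_i|\Gamma_i|^2\Big)a_i,\qquad g=\Big(\sum_ig_i^2\Big)^{1/2}.
\]
\end{definition}

The number $a_i$ will be the $L^2$ norm of a jet along $\Gamma_i$. The next lemma says that this jet exerts the force $a_i^2K(\Gamma_i)$, and that a force of size $|g_i|$ is needed to maintain it.

\begin{lemma}\label{lem:jet}
Given a jet system and $\eps>0$, for every sufficiently small $\nu>0$ there are smooth fields $U,G$ such that, at all times,
\begin{gather*}
\Big\|\cN(U)-\nu\Delta U-G-\cN(v)+\sum_ia_i^2K(\Gamma_i)\Big\|\le\eps,\qquad\norm{G}\le g+\eps,\\
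\norm{U-v}_{L^1}+\norm{G}_{L^1}+\Big|\norm{U-v}^2-\sum_ia_i^2\Big|+\Big|\nu\norm{\nabla U}^2-\sum_i\mu_i|\Gamma_i|^2a_i^2\Big|\le\eps .
\end{gather*}
\end{lemma}

\begin{proof}
We modify $v$ near $\Gamma_i(t)$ for $t$ near the support of $a_i$. These regions of space-time can be taken disjoint, so it suffices to treat one triple $(\Gamma,a,\mu)$. Let $L(t)=|\Gamma(t)|$ and parametrize $\Gamma(t,\alpha)$, $\alpha\in\R/\Z$, with $|\partial_\alpha\Gamma|=L$. For small $\eta$ define
\[
\Psi(t,\alpha,\eta)=\Gamma+r\bn,\qquad\text{where}\quad\eta=L\big(r-\kappa r^2/2\big).
\]
Then $\det D\Psi=1$. The field $v-\Psi_t\circ\Psi^{-1}$ is divergence free and tangent to $\Gamma$. Hence
\[
v\circ\Psi=\Psi_t+D\Psi\,\nabla^\perp\zeta
\]
for a smooth function $\zeta(t,\alpha,\eta)$ that vanishes at $\eta=0$.

Let $h>0$ be small, and let $\nu$ be small depending on $h$. Put
\[
\Theta(\eta)=c\,h^{-1/2}\chi(2\eta/h)\sin(N\eta),\qquad N^2=\mu\nu^{-1}+\nu^{-1/2},
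\]
where $c=O(1)$ is chosen so that $\int\Theta^2=1$. Note that $\int\Theta=0$. Let $\chi_0(t)$ be a cutoff equal to one near the support of $a$. We define $U$ by $U\circ\Psi=\Psi_t+D\Psi\,Y$, where
\[
Y=\nabla^\perp\Big[\big(1-\chi_0(t)\chi(\eta/h)\big)\zeta\Big]+\Big(\frac aL\Theta(\eta),0\Big).
\]
Then $U-v$ is the skew gradient of a smooth function supported in $|\eta|\le2h$, so $U$ extends by $v$ to a smooth field. Let $w$ be the smooth field given by $w\circ\Psi=\Theta\Psi_\alpha/L$. With constants independent of $h$ and $\nu$,
\begin{equation}\label{w}
\norm{w}=1+O(h),\qquad\norm{w}_{L^1}+\norm{U-v-aw}=O(h^{1/2}).
\end{equation}

In the new coordinates, the acceleration $\partial_tU+U\cdot\nabla U$ is
\[
\Psi_{tt}+2D\Psi_t\,Y+D^2\Psi(Y,Y)+D\Psi\,(\partial_tY+Y\cdot\nabla Y).
\]
Off the support of $a\Theta$, in the layer $|\eta|\le2h$, we have $Y^\alpha=O(1)$ and $Y^\eta=O(h)$. Their derivatives in $t$ and $\alpha$ obey the same bounds, and $\partial_\eta Y=O(1/h)$. So the acceleration is $O(1)$ there. On the support of $a\Theta$ we have $Y=(a\Theta/L,0)$. There $\nabla\eta=L\bn+O(h)$ and
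\[
\Psi_{t\alpha}=\frac{\dot L}{L}\Psi_\alpha+c_1(t,\alpha)\nabla\eta+O(h),\qquad\Psi_{\alpha\alpha}=L\kappa\nabla\eta+O(h),
\]
with a smooth function $c_1$. Since $h\Theta^2=O(1)$, the acceleration equals
\begin{equation}\label{acc}
\Big(\dot a+\frac{\dot L}{L}a\Big)w+\frac{2ac_1}{L}\,\Theta\nabla\eta+\frac{a^2\kappa}{L}\,\Theta^2\nabla\eta+O(1)
\end{equation}
throughout the layer. The last term has $L^2$ norm $O(h^{1/2})$.

We test the two normal terms with $\phi=\nabla^\perp\psi\in H$. Since $\Psi$ preserves area, $\nabla\eta\cdot\phi=\partial_\alpha(\psi\circ\Psi)$. For a smooth function $c_2(\alpha)$ and $j=1,2$, it follows that
\[
(c_2\Theta^j\nabla\eta,\phi)=\int\Theta^j(\eta)I(\eta)\,d\eta,\qquad I(\eta)=-\int\partial_\alpha c_2\;\psi\circ\Psi\,d\alpha .
\]
Here $I(0)=\int_\Gamma c_2\,\bn\cdot\phi\,ds$, and $|I(\eta)-I(0)|\le C|\eta|^{1/2}\norm{\phi}$ by the Cauchy-Schwarz inequality. Using $\int\Theta=0$, $\int\Theta^2=1$ and \eqref{defV}, we deduce from \eqref{acc} that
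\[
\cN(U)=\cN(v)-a^2K(\Gamma)+\Big(\dot a+\frac{\dot L}{L}a\Big)w+O(h^{1/2})\quad\text{in }H .
\]

Finally fix $h$ and let $\nu\to0$. Then $\nu N^2\to\mu$ and $\nu N\to0$. As $|\nabla\eta|^2=L^2+O(h)$,
\[
-\nu\Delta U=\mu L^2aw+O(h)+o(1)\quad\text{in }H .
\]
Pairing this with $U$ and using \eqref{w} gives $\nu\norm{\nabla U}^2=\mu L^2a^2+O(h^{1/2})+o(1)$. All the claims follow with $G=(\dot a+a\dot L/L+\mu L^2a)w$.
\end{proof}

\subsection{Passing energy from one jet to the next}

By Lemma~\ref{lem:hull}, a general force is a time average of the forces of jets on different curves. Switching such jets on and off directly would require a large force $G$. We avoid this by storing the energy between two jets in a thin rotating ring. A very long and weak jet is wound around the ring. The ring unwinds it, comes to rest and leaves its energy in the jet. Later the process runs backwards.

\begin{lemma}\label{lem:ring}
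Let $v$ be a smooth field vanishing on a round disc $B$, let $a>0$ be smooth, and divide $[0,T]$ into finitely many intervals $I_j$. Let $Z(t)$ be a disc disjoint from $B$, and let each $\gamma_j(t)$ bound a disc disjoint from $B\cup Z(t)$, all transported by $v$. Write $K(t)=K(\gamma_j(t))$ for $t\in I_j$.

For all $\eps>0$ and $q<\infty$ there are a smooth field $z$ supported in $B$ and a jet system with velocity $v+z$, with all $\mu_i=0$ and all $\Gamma_i$ disjoint from $Z$, such that
\begin{gather}
\norm{z}_{L^1}+\Big|\norm{z}^2+\sum_ia_i^2-a^2\Big|\le\eps\quad\text{at all times},\label{ring1}\\
\Big\|\cN(v+z)-\sum_ia_i^2K(\Gamma_i)-\cN(v)+a^2K\Big\|_{L^q_t}\le\eps,\label{ring2}\\
\norm{g}_{L^q_t}\le\norm{\dot a+a(K,v)}_{L^q_t}+\eps.\label{ring3}
\end{gather}
\end{lemma}

\begin{proof}
We choose, in this order, a short time $\theta$, a profile $S$, a small angle $c_0$, a number of turns $n$ and a number of curves $M$. They are the same for all $j$. We work on one interval $I=I_j$ and write $\gamma=\gamma_j$ and $\Lambda(t)=|\gamma(t)|$, so that $\dot\Lambda/\Lambda=(K,v)$.

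\emph{Step 1: The motion of the ring.} Let $\tau=\theta^2$. Let $I^0$ be $I$ with a piece of length $2\theta$ removed at either end, and let $s(t)$ be the signed distance from $t$ to $I^0$, negative on the left. With $\sigma=as/(\tau\Lambda)$, define
\[
\xi=\sgn(s)\,\Lambda\big(\sqrt{1+\sigma^2}-1\big),\qquad A=\frac{\chi(2s/\theta)\,a}{\sqrt{1+\sigma^2}} .
\]
Up to scaling, $\xi$ will be the angle of the ring and $\Lambda+|\xi|$ the length of the jet, whose amplitude is $A$. The functions
\begin{gather*}
R_1=\tau\ddot\xi-\frac{A^2\sgn\xi}{\tau(\Lambda+|\xi|)},\qquad R_2=\frac{A^2\Lambda}{\Lambda+|\xi|}-a^2,\\
R_3=\dot A+A\frac{d}{dt}\log(\Lambda+|\xi|)-\dot a-a(K,v)
\end{gather*}
vanish in the interior of $I^0$, with the convention $\sgn0=0$. We claim that they are bounded independently of $\theta$. This is clear for $R_2$. For $R_3$ it follows from $A(\Lambda+|\xi|)=\chi(2s/\theta)a\Lambda$, because $|\sigma|\ge c/\theta$ wherever the cutoff differs from one. For $R_1$, write $\tau|\xi|=|X|-\tau\Lambda$ with $X=(\tau\Lambda,as)\in\R^2$. Outside $I^0$ we have $\ddot X=O(1)$ and $X\wedge\dot X=\tau\Lambda a(1+O(|s|))$. Since $\tau^2|s|\le C|X|^3$,
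\[
\sgn(s)\,\tau\ddot\xi=\frac{(X\wedge\dot X)^2}{|X|^3}+O(1)=\frac{a^2}{\tau\Lambda(1+\sigma^2)^{3/2}}+O(1).
\]
The main term equals $A^2/(\tau(\Lambda+|\xi|))$ where the cutoff is one, and is $O(\theta)$ elsewhere. This proves the claim. We also have $\tau\dot\xi=a|\sigma|/\sqrt{1+\sigma^2}+O(\theta)$. Hence
\begin{equation}\label{mech}
\norm{R_i}_{L^q(I)}\le C\theta^{1/q},\qquad\tau^2\dot\xi^2+A^2=a^2+O(\theta).
\end{equation}
On the \emph{end pieces}, by which we mean the points of $I$ within $\theta$ of $\partial I$,
\begin{equation}\label{ends}
A=0,\qquad\xi\ne0,\qquad\tau\dot\xi=a+O(\theta),\qquad\tau\ddot\xi=O(1).
\end{equation}

To make $\xi$ and $A$ smooth, mollify $s$ at its two corners. The quantities $\dot s$ and $s\ddot s$ remain bounded. On either half of $I$, $\xi$ and $A$ are smooth functions of $t$ and $s^2$. Thus they change only on arbitrarily short intervals, on which $\dot\xi$ and $A-a$ are arbitrarily small and $|R_i|\le C_\theta$. So \eqref{mech} and \eqref{ends} persist. Since $|\xi|$ is comparable to $s^2$ for fixed $\theta$, we also have
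\begin{equation}\label{quad}
\dot\xi^2\le C_\theta|\xi| .
\end{equation}

\emph{Step 2: The twist.} Choose a smooth, odd, compactly supported function $S:\R\to[-1,1]$ with $\{S=1\}=[-1-\omega,-1]$, where $0<\omega<1$. Let
\[
Q(y)=\frac1\omega\int_{-\infty}^yS\,\mathbf 1_{\{|S|=1\}}\,dy' .
\]
This trapezoid equals $1$ on $[-1,1]$ and vanishes for $|y|\ge1+\omega$. We can make both $\omega$ and $\norm{Q+S'}_{L^2(\R)}$ as small as we wish: take $S$ close to $-y$ in $H^1(-1,1)$, and let it return slowly to zero for $|y|>1+\omega$. Since $1\pm S$ are nonnegative with bounded second derivatives, $|S'|\le C\sqrt{1-S^2}$.

For $k\in\R$ define an angle $\varphi(k,y)\in(-\pi/2,\pi/2)$ and a function $\Xi$ by
\[
\sin\varphi=\lambda S(y),\qquad\lambda=\frac{k}{\sqrt{1+k^2}},\qquad\Xi(k,y)=\frac1\omega\int_{-\infty}^y\tan\varphi\,dy' .
\]
Then $|\partial_y\varphi|\le C$ uniformly in $k$. As $S$ is odd, the support of $\Xi(k,\cdot)$ lies in a fixed interval. We have $\tan\varphi=kS\,(1+k^2(1-S^2))^{-1/2}$, so
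\begin{equation}\label{tan}
\partial_k\tan\varphi=\frac{S}{(1+k^2(1-S^2))^{3/2}},\qquad
k\,\partial_k^2\tan\varphi=\frac{-3Sk^2(1-S^2)}{(1+k^2(1-S^2))^{5/2}} .
\end{equation}
These are bounded, and tend to $S\mathbf 1_{\{|S|=1\}}$ and $0$ as $|k|\to\infty$. Therefore $\partial_k\Xi$ and $k\partial_k^2\Xi$ are bounded, and tend to $Q$ and $0$ uniformly in $y$.

Let $3\rho$ be the radius of $B$, and let $(r,\vartheta)$ be polar coordinates at its center. Set
\[
\ell=\frac{\tau^2}{\pi\rho^2n^2},\qquad y=\frac1\ell\log\frac r\rho,\qquad k(t)=\frac{n\,\xi(t)}{2\ell\rho\omega},\qquad
\Phi_t(r,\vartheta)=\big(r,\vartheta+\ell\omega\,\Xi(k(t),y)\big).
\]
The map $\Phi_t$ is the identity outside an annulus of width $O(\ell)$ around $r=\rho$. It takes each ray to a curve making the angle $\varphi$ with the radial direction. For a compactly supported profile $p(y)$ write
\[
[p]=\frac{n}{2\tau}\,p(y)e^{\ell y}e_\vartheta\in H,\qquad\text{so that}\quad\norm{[p]}^2=\frac12\int p^2e^{4\ell y}dy .
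\]
The velocity of $\Phi_t$ and its time derivative are
\[
z=\tau\dot\xi\,[\partial_k\Xi],\qquad\partial_tz=\tau\ddot\xi\,[\partial_k\Xi]+\tau\frac{\dot\xi^2}{\xi}\,[k\partial_k^2\Xi],
\]
and both vanish where $\xi=0$.

In the rest of the proof, $o(1)$ denotes a quantity that is bounded uniformly in $t$ and $n$ and tends to zero for each $t$ as $n\to\infty$. Such a quantity tends to zero in $L^q_t$. Since $|k(t)|\to\infty$ when $\xi(t)\ne0$, \eqref{quad} gives
\begin{equation}\label{z}
\sup_t\big\|z-\tau\dot\xi[Q]\big\|\to0,\qquad\partial_tz=\tau\ddot\xi[Q]+o(1)\quad\text{in }H .
\end{equation}
On the end pieces we interpolate between $z$ and $a(t)[\partial_k\Xi(n,\cdot)]$, using a cutoff in time with derivative $O(1/\theta)$, so that $z$ equals the second field near $\partial I$. That field does not depend on $j$, so $z$ is smooth on $[0,T]$. By \eqref{ends} and \eqref{z},
\begin{equation}\label{zends}
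\norm{\partial_tz}\le C+o(1)\quad\text{on the end pieces},
\end{equation}
with $C$ independent of $\theta$ and $S$. By \eqref{mech}, for large $n$ and all $t$,
\begin{equation}\label{zenergy}
\big|\norm{z}^2+A^2-a^2\big|\le C(\theta+\omega),
\end{equation}
again with such a constant, and $\norm{z}_{L^1}=O(\ell^{1/2})$. Since $z$ is a circular flow and $v=0$ on $B$,
\begin{equation}\label{Nz}
\cN(v+z)=\cN(v)+\partial_tz .
\end{equation}

\emph{Step 3: Length and force of the twisted rays.} The twist adds to each ray the length
\[
\mathcal E(k)=\ell\rho\int\Big(\frac1{\cos\varphi}-1\Big)e^{\ell y}dy,\qquad\text{with}\quad
\mathcal E'(k)=\ell\rho\lambda\int S\,\partial_k\tan\varphi\;e^{\ell y}dy .
\]
By \eqref{tan}, $\mathcal E'(k)/(2\ell\rho\omega)$ is bounded and tends to $\pm1$ as $k\to\pm\infty$ and $\ell\to0$. Hence $L(t)=2n\Lambda(t)+2\mathcal E(k(t))$ satisfies
\begin{equation}\label{L}
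\frac{L}{2n}=\Lambda+|\xi|+o(1),\qquad\frac{\dot L}{2n}=\frac{d}{dt}(\Lambda+|\xi|)+o(1).
\end{equation}

Let $W_c\in H$ represent the functional $\phi\mapsto-\int\kappa\,\bn\cdot\phi\,ds$ along the image under $\Phi_t$ of the ray $\vartheta=c$. We claim that for every measurable weight $w$ on the circle with $|w|\le2$,
\begin{equation}\label{W}
\Big\|\frac1{2\pi n}\int_{-\pi}^{\pi}w(c)W_c\,dc+\frac\lambda\tau[S']\Big\|\le C\norm{w-1}_{L^2(-\pi,\pi)}+\frac Cn,
\end{equation}
where $C$ depends on $\theta$ and $S$. Along the twisted rays,
\[
\kappa=\frac{\sin\varphi}{r}+\partial_r\sin\varphi,\qquad\bn=\cos\varphi\,e_\vartheta-\sin\varphi\,e_r,\qquad ds\,dc=\frac{dx}{r\cos\varphi}.
\]
For $\phi=\nabla^\perp\psi$, the first term of $\kappa$ contributes $\int\psi\,\partial_r(r^{-1}\sin\varphi)\,dr$ to $(W_c,\phi)$. After integration in $c$, this is bounded by $C/\ell$ times the integral of $|\psi|$ over the annulus. By the trace theorem on circles, that is at most $C\norm{\phi}$. The second term of $\kappa$ contributes $P(w\mathbf d)$ to $\int wW_c\,dc$, where $w$ is constant along each twisted ray and
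\[
\mathbf d=-\frac{\partial_r\varphi}{r}\,(\cos\varphi\,e_\vartheta-\sin\varphi\,e_r).
\]
Since $|\mathbf d|\le C/\ell$, we have $\norm{(w-1)\mathbf d}\le C\ell^{-1/2}\norm{w-1}_{L^2}\le Cn\norm{w-1}_{L^2}$. The radial part of $\mathbf d$ is a gradient, and so
\[
\frac{P\mathbf d}{2\pi n}=-\frac{\lambda S'}{2\pi n\ell r^2}\,e_\vartheta=-\frac\lambda\tau\,[S'e^{-3\ell y}].
\]
This proves \eqref{W}.

\emph{Step 4: The curves.} Use coordinates in $\R/\Z\times[-1,1]$ on a thin collar of $\gamma(0)$ that misses $B\cup Z(0)$. Let $\eta_0$ be a smooth increasing bijection of $[-1,1]$ that vanishes to infinite order at $0$ and has positive derivative elsewhere. Let $\eta_n:[-1,n+1]\to[-1,1]$ be obtained by inserting at $0$ an interval of length $n$ on which it vanishes. Consider the two arcs
\[
\alpha\mapsto(\alpha,\eta_n(\alpha)),\qquad\alpha\mapsto(\alpha+\tfrac12,\eta_n(\alpha)).
\]
Each crosses the collar and runs $n$ extra times around $\gamma(0)$ on the way. Join their inner ends smoothly by an embedded arc in the region enclosed by the collar. Join their outer ends by an embedded arc in the exterior region that misses $Z(0)$ and meets $B$ exactly in its vertical diameter. The joining arcs do not depend on $n$. Call the resulting curve $\Gamma^n$. It is a $C^\infty$ limit of embedded double spirals, obtained by making $\eta_n$ strictly increasing.

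For $c\in[c_0,\pi-c_0]$, let $\Gamma^n_c$ be $\Gamma^n$ with the diameter replaced by the graph
\[
x_1=h_1\big(h_2(x_2)\cot c\big),
\]
in coordinates centered in $B$. Here $h_1$ is smooth, nondecreasing, bounded by $2\rho$ and equal to the identity on $[-3\rho/2,3\rho/2]$. The function $h_2$ is smooth with $0\le h_2\le|x_2|$. It equals $|x_2|$ for $\frac\rho2\sin c_0\le|x_2|\le\frac{3\rho}2$ and vanishes for $|x_2|\ge2\rho$. These graphs are weakly ordered in $c$, and in the annulus $\rho/2<r<3\rho/2$ the graph consists exactly of the rays $\vartheta=\pm c$.

Let $X_t$ be the flow of $v$, which is the identity on $B$, and put $\Gamma_c(t)=\Phi_tX_t\Gamma^n_c$. Away from the end pieces, these curves are transported by $v+z$. At all other times in $[0,T]$ we define them by transport with $v+z$. Length and the first integral in \eqref{defV} are additive over arcs. So, away from the end pieces,
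\[
|\Gamma_c|=L+|X_t\Gamma^0_c|,\qquad V(\Gamma_c)=2n\Lambda K+W_c+W_{-c}+V(X_t\Gamma^0_c).
\]
The last term in each formula is independent of $n$. We apply \eqref{W} with
\[
w(\pm c)=\frac{\pi}{\pi-2c_0}\,\frac{L}{|\Gamma_c|}\quad\text{for }c\in[c_0,\pi-c_0],
\]
and $w=0$ at all other angles. With \eqref{L} and $\lambda=\sgn\xi+o(1)$, this gives
\[
\fint_{c_0}^{\pi-c_0}K(\Gamma_c)\,dc=\frac1{\Lambda+|\xi|}\Big(\Lambda K-\frac{\sgn\xi}{\tau}[S']\Big)+O(c_0^{1/2})+o(1).
\]
Combining it with \eqref{z}, we find away from the end pieces that
\begin{equation}\label{res}
\partial_tz-A^2\fint_{c_0}^{\pi-c_0}K(\Gamma_c)\,dc+a^2K
=R_1[Q]-R_2K+\frac{A^2\sgn\xi}{\tau(\Lambda+|\xi|)}[Q+S']+O(c_0^{1/2})+o(1).
\end{equation}
On the end pieces, the left hand side is bounded by $C+o(1)$ because of \eqref{zends}. By \eqref{mech}, its norm in $L^q(I;H)$ becomes as small as we wish if we choose $\theta$, $S$, $c_0$ and $n$ in this order. Moreover, \eqref{L} gives, uniformly in $c$,
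\begin{equation}\label{amp}
\dot A+A\frac{d}{dt}\log|\Gamma_c|=\dot a+a(K,v)+R_3+o(1).
\end{equation}

\emph{Step 5: The jet system.} By Lemma~\ref{lem:V}, $K(\Gamma_c(t))$ is continuous in $(c,t)$. We may therefore replace the average in \eqref{res} by the average over $M$ equally spaced values $c_i$, with an arbitrarily small error.

It remains to separate the curves. Replace $\Gamma^n$ by a nearby embedded curve that agrees with it outside the collar. Take a smooth vector field that is transversal to this curve and equals $(1,0)$ on $B$. Number the $M$ graphs from left to right, and move the $i$-th curve along the field for the time $i\delta$. For small $\delta>0$ we obtain disjoint embedded curves that miss $Z(0)$ and are as close to $\Gamma^n_{c_i}$ in $C^\infty$ as we wish. Let $\Gamma_i(t)$ be obtained from them in the same way as $\Gamma_c(t)$ from $\Gamma^n_c$, and put $a_i=A/\sqrt M$ on $I$ and $a_i=0$ elsewhere.

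Amplitudes belonging to different intervals have disjoint supports, so this is a jet system. By Lemma~\ref{lem:V} and \eqref{length}, the separation changes \eqref{res} and \eqref{amp} arbitrarily little. Now \eqref{ring1} follows from \eqref{zenergy}, \eqref{ring2} from \eqref{Nz} and \eqref{res}, and \eqref{ring3} from \eqref{amp}.
\end{proof}

\subsection{Viscous flows with a prescribed large scale part}

In the next proposition, $a^2$ is the energy of the working jets and the ring, $b^2$ is the energy of the dissipating jet, and $m$ is the rate at which viscosity damps that jet.

\begin{proposition}\label{prop}
Let $v,f$ be smooth fields and let $a,m>0$ and $b\ge0$ be smooth functions on $[0,T]$ such that
\begin{equation}\label{hyp}
\dot b+\Big(\frac{\dot m}{2m}+m\Big)b=0,\qquad\norm{\cN(v)-f}_*+b^2<a^2 .
\end{equation}
Set $\Pi=\frac12\frac{d}{dt}\big(a^2+b^2-\cL(v,f)\big)+mb^2$. Given $\eps>0$ and $q<\infty$, for every sufficiently small $\nu>0$ there are smooth fields $U,F,G$ with
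\[
\cN(U)-\nu\Delta U=F+G,\qquad\norm{F-f}_{L^q_t}\le\eps,\qquad\norm{G}_{L^q_t}\le\norm{\Pi/a}_{L^q_t}+\eps,
\]
such that, at all times,
\[
\norm{U-v}_{L^1}+\norm{G}_{L^1}+\big|\norm{U-v}^2-a^2-b^2\big|+\big|\nu\norm{\nabla U}^2-mb^2\big|\le\eps .
\]
\end{proposition}

\begin{proof}
Fix two distinct points $p_0,p_1\in D$. If $v=\nabla^\perp\psi$, then the fields
\[
v-\sum_{i=0,1}\nabla^\perp\Big[\chi(|x-p_i|/r)\big(\psi(t,x)-\psi(t,p_i)\big)\Big]
\]
vanish near both points and tend to $v$ in $C^1([0,T];H)$ as $r\to0$. By \eqref{star} they satisfy \eqref{hyp} for small $r$, and the corresponding functions $\Pi$ converge uniformly. So we may assume that $v$ vanishes near $p_0$ and $p_1$. The same formula shows that smooth elements of $H$ vanishing near $p_0$ are dense in $H$. Below, $\delta>0$ is arbitrary, and the constants in $O(\delta)$ depend only on $v,f,a,b,m$ and $T$.

\emph{Step 1: The curves.} By \eqref{hyp} and Lemma~\ref{lem:hull}(b), at each time $(\cN(v)-f)/(a^2-b^2)$ lies within $\delta$ of a finite convex combination of forces $K(\gamma)$. Here each $\gamma$ bounds a disc missing $p_0$ and $p_1$. If we transport these curves by $v$, the same approximation holds at nearby times. By compactness, finitely many transported curves suffice for all of $[0,T]$, with weights that are step functions. Their discs never meet a small ball around $p_1$ in which $v=0$.

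In coordinates centered at $p_1$, put
\[
v_1=v-\dot\sigma(t)\,\nabla^\perp\big[\chi(|x|/r)\,x_1x_2\big].
\]
For $r'\ll r$, this field transports the elliptical disc $Z(t)$ with semi-axes $r'e^{\pm\sigma(t)}$. Its perimeter has positive derivative with respect to $\sigma>0$ and is unbounded. Hence we can choose a smooth $\sigma(t)$, independent of $r$ and $r'$, and a constant $\mu>0$ such that $\Gamma_0=\partial Z$ satisfies $\mu|\Gamma_0|^2=m$. By \eqref{length}, $(K(\Gamma_0),v_1)=\dot m/(2m)$. Both $v_1-v$ and $\cN(v_1)-\cN(v)$ are $O(r^2)$ in $H$. We take $r$ so small that they are at most $\delta$ and the curves already chosen are not affected.

By Lemma~\ref{lem:hull}(a), applied to slightly larger ellipses, and by Lemma~\ref{lem:V},
\[
-K(\Gamma_0(t))\in\mathcal C\big(D\setminus(Z(t)\cup\{p_0\})\big).
\]
We approximate this force in the same way. Then we combine the two approximations with the weights $1-b^2/a^2$ and $b^2/a^2$. This yields finitely many curves $\gamma^i(t)$, transported by $v_1$ and bounding discs that miss $Z(t)\cup\{p_0\}$. It also yields piecewise smooth weights $w_i(t)\ge0$ with sum one, such that $\bar K=\sum_iw_iK(\gamma^i)$ satisfies
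\begin{equation}\label{mean}
\cN(v_1)-f-b^2K(\Gamma_0)-a^2\bar K=O(\delta)\quad\text{in }H .
\end{equation}
We pair \eqref{mean} with $v_1$. Since $(\cN(v)-f,v)=-\frac12\frac{d}{dt}\cL(v,f)$ and $b^2\dot m/(2m)=-b\dot b-mb^2$, we obtain
\begin{equation}\label{meana}
\dot a+a(\bar K,v_1)=\Pi/a+O(\delta).
\end{equation}

\emph{Step 2: One curve at a time.} Choose step functions $i_N(t)$ such that $\mathbf 1_{\{i_N=i\}}\to w_i$ weakly-$*$ in $L^\infty(0,T)$. To do so, divide $[0,T]$ into $N$ equal intervals and split each in the proportions given by the averages of the $w_i$. Let $K_N(t)=K(\gamma^{i_N(t)}(t))$. The forces $K(\gamma^i(t))$ form a compact subset of $H$. So there is an orthogonal projection $P_0$, onto a finite dimensional space of smooth elements of $H$ vanishing near $p_0$, that changes each of them by at most $\delta$. Define
\[
\tilde v=v_1+\int_0^ta^2P_0(K_N-\bar K)\,ds,\qquad\tilde a=a-\int_0^ta\,(K_N-\bar K,v_1)\,ds .
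\]
As $N\to\infty$, we have $\tilde v\to v_1$ in $C([0,T];C^\infty(D))$ and $\tilde a\to a$ uniformly. Let $\tilde\gamma^i$, $\tilde Z$ and $\tilde\Gamma_0$ be transported by $\tilde v$ from the same initial positions. They converge smoothly to $\gamma^i$, $Z$ and $\Gamma_0$, uniformly in time. Put $\tilde K(t)=K(\tilde\gamma^{i_N(t)}(t))$. For large $N$, \eqref{mean} and \eqref{meana} give
\begin{equation}\label{tilde}
\norm{\cN(\tilde v)-f-b^2K(\tilde\Gamma_0)-\tilde a^2\tilde K}_{L^q_t}+\norm{\dot{\tilde a}+\tilde a(\tilde K,\tilde v)-\Pi/a}_{L^q_t}=O(\delta).
\end{equation}
In addition, uniformly in time,
\begin{equation}\label{tilde2}
\norm{\tilde v-v}+|\tilde a-a|+\big|\mu|\tilde\Gamma_0|^2-m\big|+\Big|(K(\tilde\Gamma_0),\tilde v)-\frac{\dot m}{2m}\Big|=O(\delta).
\end{equation}
The functions $\tilde v$ and $\tilde a$ are Lipschitz in time, so their time mollifications converge in $W^{1,q}$. We may therefore assume that they are smooth, without losing \eqref{tilde} or \eqref{tilde2}.

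\emph{Step 3: Conclusion.} Let $B$ be a small round disc around $p_0$ on which $\tilde v=0$ and which misses $\tilde Z$ and the discs bounded by the $\tilde\gamma^i$. Apply Lemma~\ref{lem:ring} to $\tilde v$, $\tilde a$ and $\tilde K$, with tolerance $\delta$. To the resulting jet system, whose velocity is $\tilde v+z$, add the triple $(\tilde\Gamma_0,b,\mu)$. By \eqref{hyp} and \eqref{tilde2}, the quantity $g_i$ of this triple is $O(\delta)$. Hence, by \eqref{tilde}, the enlarged system satisfies
\[
\Big\|\cN(\tilde v+z)-\sum_ia_i^2K(\Gamma_i)-f\Big\|_{L^q_t}=O(\delta),\qquad\norm{g}_{L^q_t}\le\norm{\Pi/a}_{L^q_t}+O(\delta).
\]
Let $U,G$ be given by Lemma~\ref{lem:jet}, with a tolerance chosen after $z$, and put $F=\cN(U)-\nu\Delta U-G$. Since $U-\tilde v-z$ is arbitrarily small in $L^1$, it is almost orthogonal to $z$. Thus $\norm{U-v}^2=\norm{z}^2+\sum_ia_i^2+O(\delta)=a^2+b^2+O(\delta)$. The other estimates follow directly from the two lemmas, once $\delta$ is small.
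\end{proof}

We use the proposition in two ways: to reduce the error in the Euler equations, and to produce viscous dissipation.

\begin{corollary}\label{cor}
Let $E,\delta>0$ and $0<\beta<1$. Let $v,f$ be smooth fields with
\begin{equation}\label{budget}
\norm{\cN(v)-f}_*<\delta+\cL(v,f)-Et^\beta\quad\text{on }[0,T].
\end{equation}
Let $\eps>0$ and $q<\infty$.

\emph{(a)} There are smooth fields $U,F$ with $\norm{F-f}_{L^q_t}\le\eps$ and, at all times,
\begin{gather*}
\norm{U-v}_{L^1}+\norm{\cN(U)-F}_*+\big|\cL(U,F)-Et^\beta\big|\le\eps,\\
\norm{U-v}^2\le\delta+\cL(v,f)-Et^\beta+\eps .
\end{gather*}

\emph{(b)} For every sufficiently small $\nu$ there is a smooth solution $U$ of the Navier-Stokes equations, with viscosity $\nu$ and a smooth force $F$, such that $\norm{F-f}_{L^q_t}\le\eps$, $\norm{U(0)-v(0)}^2\le\delta+\eps$ and, at all times,
\[
\norm{U-v}_{L^1}+\Big|2\nu\int_0^t\norm{\nabla U}^2ds-\frac{1-\beta}{1+\beta}Et^\beta\Big|\le\eps .
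\]
\end{corollary}

\begin{proof}
For (a), apply Proposition~\ref{prop} with $b=0$, $m=1$, a smooth $a^2$ uniformly close to the right hand side of \eqref{budget}, and a tolerance much smaller than $\eps$. By \eqref{star}, $\cN(U)-F=G+\nu\Delta U$ is small in $\norm{\cdot}_*$. Since $v$ and $f$ are bounded and $U-v$ is small in $L^1$, the function $\cL(U,F)$ is uniformly close to $\cL(v,f)+a^2(0)-a^2$, and hence to $Et^\beta$.

For (b), let $t_0>0$ be small and put
\[
m=\frac{1-\beta}{2(t+t_0)},\qquad b^2=\frac{\beta E}{1+\beta}(t+t_0)^\beta,\qquad a^2=\delta+\cL(v,f)-\frac{b^2-b^2(0)}{\beta}.
\]
The first condition in \eqref{hyp} holds. Since $a^2-b^2\ge\delta+\cL(v,f)-E(t+t_0)^\beta$, so does the second when $t_0$ is small. We have $2mb^2=\frac{1-\beta}{\beta}\frac{d}{dt}b^2$, and therefore $\Pi=0$. Thus the field $G$ in Proposition~\ref{prop} is small in $L^q_t$, and we include it in $F$. Finally, as $t_0\to0$,
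\[
a^2(0)+b^2(0)\to\delta,\qquad 2\int_0^tmb^2ds\to\frac{1-\beta}{1+\beta}Et^\beta\quad\text{uniformly in }t. \qedhere
\]
\end{proof}

\subsection{Making the data independent of the viscosity}

We now alternate the two parts of Corollary~\ref{cor}. Each application changes the initial velocity by an amount that is summable in $L^2$ and arbitrarily small in $L^1$. By Lemma~\ref{lem:stab}, such changes are almost invisible at the viscosities chosen earlier.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\delta_n=4^{1-n}\delta_1$, with $\delta_1$ small in terms of $\eps_0$. Choose smooth fields $h_n$, for even $n$, such that every tail of this sequence is dense in $L^2(0,1;H)$. We construct smooth pairs $(v_n,f_n)$, $n\ge1$, with
\begin{equation}\label{ind}
\norm{\cN(v_n)-f_n}_*\le\delta_n,\qquad\big|\cL(v_n,f_n)-Et^\beta\big|\le\delta_n\qquad\text{on }[0,1].
\end{equation}
We also construct radii $r_n>0$. In step $n$, Corollary~\ref{cor} is always used with $q=q_0+n$ and with a tolerance
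\begin{equation}\label{tol}
\eps\le\delta_{n+1},\qquad\eps\le2^{-n-4}\min\{\eps_0,\text{ all }r_j\text{ defined so far}\}.
\end{equation}

In step $0$, the pair $(v_0,f_0)$ satisfies \eqref{budget} with $\delta=E+\delta_1$. Part (a) gives $(v_1,f_1)$ with \eqref{ind} and $\norm{v_1-v_0}^2\le E+2\delta_1$. Step $n\ge1$ will give
\begin{equation}\label{incr}
\sup_t\norm{v_{n+1}-v_n}\le8\sqrt{\delta_n}.
\end{equation}
Together with \eqref{tol}, this bounds $\sup_t\norm{v_n}+\norm{f_n}_{L^2_t}$ by a constant $R$ known in advance.

\emph{The viscous solution in step $n$.} Let $n$ be odd. By \eqref{ind}, the pair $(v_n,f_n)$ satisfies \eqref{budget} with $\delta=3\delta_n$. Let $U_n,F_n$ be given by part (b), with a viscosity $\nu_n\le2^{-n}$, and put $f_n'=F_n$.

Let $n$ be even, and set $\hat v=v_n+\int_0^t(h_n-f_n)\,ds$. Then $\norm{\hat v-v_n}\le(R+\norm{h_n}_{L^2_t})\sqrt t$. By \eqref{star} and \eqref{ind},
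\[
\norm{\cN(\hat v)-h_n}_*+\big|\cL(\hat v,h_n)-Et^\beta\big|\le2\delta_n+C_R\big(1+\norm{h_n}_{L^2_t}\big)^2\sqrt t .
\]
For $F\in L^2(0,1;H)$, let $T(F)$ be the largest $t\le1$ with $C_R(1+\norm{F}_{L^2_t})^2t^{1/2-\beta}\le E/2$. This is a positive continuous function of $F$, because $\beta<1/2$. On $[0,T(h_n)]$, the pair $(\hat v,h_n)$ satisfies \eqref{budget} with $\delta=3\delta_n$ and with $E/2$ in place of $E$. Let $U_n,F_n$ be given by part (b), with $\nu_n\le2^{-n}$. Extend $F_n$ by $h_n$ to $[0,1]$, extend $U_n$ as the corresponding solution, and put $f_n'=f_n$.

In both cases, Lemma~\ref{lem:stab} provides $r_n>0$ such that
\begin{equation}\label{stab}
\sup_{1/n\le t\le1}\norm{u_{\nu_n}[\bar w,F](t)-U_n(t)}\le\frac1n
\end{equation}
whenever $\norm{\bar w}\le R$ and $\norm{\bar w-U_n(0)}_{L^1}+\norm{F-F_n}_{L^2_t}\le r_n$.

\emph{The next pair.} Let $w_n=U_n(0)-v_n(0)$, so that $\norm{w_n}^2\le4\delta_n$ and $\norm{w_n}_{L^1}\le\eps$. Set
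\[
v_n'=v_n+w_n+\int_0^t(f_n'-f_n)\,ds .
\]
Then $v_n'(0)=U_n(0)$. Since $v_n$ and $f_n$ are bounded, \eqref{star} shows that
\[
\norm{\cN(v_n')-f_n'}_*\le5\delta_n+C_n\eps,\qquad\big|\cL(v_n',f_n')-\cL(v_n,f_n)\big|\le C_n\eps,
\]
where $C_n$ depends only on $v_n$, $f_n$ and $\delta_n$. We take the tolerance in part (b) so small that $C_n\eps\le\delta_n$. Then $(v_n',f_n')$ satisfies \eqref{budget} with $\delta=9\delta_n$. Part (a) gives $(v_{n+1},f_{n+1})$ with \eqref{ind} and $\norm{v_{n+1}-v_n'}^2\le12\delta_n$. This proves \eqref{incr} and completes the step.

\emph{The limit.} By \eqref{incr} and \eqref{tol}, $v_n\to u$ in $C([0,1];H)$ and $f_n\to f$ in every $L^q(0,1;H)$. Set $\bar u=u(0)$. Statement (i) holds if $\delta_1$ is small. By \eqref{ind}, $u$ is a weak solution of the Euler equations with $\cL(u,f)=Et^\beta$, which is (iii).

We have $U_n(0)\to\bar u$ in $H$. By \eqref{tol}, the changes of the initial velocity in $L^1$ and of the force in $L^2_t$ made after the choice of $r_n$ add up to at most $r_n$. Hence \eqref{stab} applies to $(\bar u,f)$ for odd $n$, and to $(\bar u,F_n)$ for even $n$.

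Let $n\to\infty$ through odd values, and write $u_{\nu_n}=u_{\nu_n}[\bar u,f]$. Both $u_{\nu_n}$ and $U_n$ are bounded in $C([0,1];H)$. For each $t>0$, \eqref{stab} and $\norm{U_n-v_n}_{L^1}\to0$ show that $u_{\nu_n}(t)\to u(t)$ in $L^1$. The convergence is then also weak in $L^2$ and strong in $L^p$ for $p<2$. Moreover, $U_n(0)\to\bar u$, $F_n\to f$ and \eqref{stab} imply
\[
\cL(u_{\nu_n},f)(t)-\cL(U_n,F_n)(t)\to0 .
\]
By \eqref{NSbalance}, these two terms are the viscous dissipations of $u_{\nu_n}$ and $U_n$. The second tends to $\frac{1-\beta}{1+\beta}Et^\beta$ by construction. This proves (ii) along the odd indices.

For (iv), consider the sets
\[
O_N=\bigcup_{0<\nu<1/N}\Big\{F\in L^2(0,1;H):\ 2\nu\int_0^1\norm{\nabla u_\nu[\bar u,F]}^2dt>\frac E6\,T(F)^\beta\Big\}.
\]
They are open, by continuous dependence. Given $F$, take even indices along which $h_n\to F$. Then $F_n\to F$, and the argument just given shows that
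\[
2\nu_n\int_0^{T(h_n)}\norm{\nabla u_{\nu_n}[\bar u,F_n]}^2dt\longrightarrow\frac{1-\beta}{1+\beta}\,\frac E2\,T(F)^\beta>\frac E6\,T(F)^\beta .
\]
So $F_n\in O_N$ for large $n$, and $O_N$ is dense. By Baire's theorem, $\bigcap_NO_N$ is a dense $G_\delta$ set, and (iv) holds on it.
\end{proof}

\begin{remark}[Loss of compactness]
Statements (ii) and (iii), together with \eqref{NSbalance}, give
\[
\lim_{n\to\infty}\norm{u_{\nu_n}(t)-u(t)}^2=\frac{2\beta}{1+\beta}\,Et^\beta .
\]
Thus no subsequence converges strongly in $L^2((0,1)\times D)$, as the equivalence in~\cite{JLLN} requires. With zero noise, the constant sequences $\bar u_\nu=\bar u$ and $f_\nu=f$ meet all the assumptions on the data in~\cite[Theorem 3.1]{RW}. The bound on the structure functions assumed there is therefore not automatic, and it cannot be omitted.
\end{remark}

\begin{remark}[The role of the initial velocity]\label{rem:smooth}
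If $\bar u\in H^1$, no fixed $f\in L^2(0,T;H)$ produces anomalous dissipation. Indeed, write $f=f^1+f^2$ with $f^1$ smooth. The usual enstrophy estimate gives
\[
\nu\norm{\nabla u_\nu(t)}^2\le\nu\norm{\nabla\bar u}^2+2\nu\int_0^t\norm{\nabla f^1}\norm{\nabla u_\nu}ds+\frac12\norm{f^2}_{L^2_t}^2 .
\]
The first two terms tend to zero by \eqref{NSbalance}, and the third can be made arbitrarily small.
\end{remark}

\appendix
\section{Auxiliary results}

\begin{lemma}\label{lem:stab}
Fix $\nu,R,\eps>0$, $0<t_0\le T$, $\bar U\in H$ and $F\in L^2(0,T;H)$. There is $r>0$ such that
\[
\sup_{t_0\le t\le T}\norm{u_\nu[\bar w,h](t)-u_\nu[\bar U,F](t)}\le\eps
\]
for all $\bar w\in H$ and $h\in L^2(0,T;H)$ with $\norm{\bar w}\le R$ and $\norm{\bar w-\bar U}_{L^1}+\norm{h-F}_{L^2_t}\le r$.
\end{lemma}

\begin{proof}
Otherwise the estimate fails along a sequence with $\bar w_k\rightharpoonup\bar U$ in $H$ and $h_k\to F$ in $L^2(0,T;H)$. The solutions $u_k=u_\nu[\bar w_k,h_k]$ are bounded in $L^\infty(0,T;H)\cap L^2(0,T;H^1)$, and $\partial_tu_k$ is bounded in $L^2(0,T;H^{-1})$. By the Aubin-Lions lemma, a subsequence converges in $L^2(0,T;H)$. The limit is a weak solution with data $(\bar U,F)$, so it equals $u_\nu[\bar U,F]$. A further subsequence converges strongly in $H$ at some time $s\in(0,t_0)$. Continuous dependence on the data at time $s$ gives convergence in $C([s,T];H)$, which is a contradiction.
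\end{proof}

\end{document}
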